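\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\EE}{\mathbb E}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\si}{\sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
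\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Cov}{Cov}

\title[Conic stability and uniqueness in a magnetic field]
{Conic Stability Preservers and Uniqueness of the Gibbs Measure for
$O(N)$ Ferromagnets in a Magnetic Field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the classical $O(N)$ ferromagnet on $\ZZ^d$ in a nonzero
magnetic field has exactly one Gibbs measure, for all $N\ge2$, in all
dimensions and at all temperatures. This includes the XY and Heisenberg
models. No translation invariance is assumed, and the influence of an
arbitrary boundary condition decays exponentially. The same holds for
inhomogeneous ferromagnets on graphs of polynomial growth. The algebraic input
is a theorem of P\'olya-Schur type. For every open convex cone we classify the
heat semigroups that preserve the polynomials without zeros in the tube over
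the cone. For the Lorentz cone this gives a correlation inequality, which we
combine with a cluster representation to remove the boundary condition.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}\label{s-intro}

In 1952 Lee and Yang \cite{LY} located the zeros of the partition function of
the Ising ferromagnet. Their purpose was to show that there is no phase
transition in a nonzero magnetic field. Lieb and Sokal \cite{LS} turned their
theorem into a statement about differential operators acting on zero-free
polynomials. Borcea and Br\"and\'en \cite{BB} built on it to classify the
stability preservers in the Weyl algebra, and they later joined the Lee-Yang
and P\'olya-Schur programs into one theory \cite{BB2}.

A zero-free region makes the free energy analytic. The full absence of phase
coexistence is a different assertion: {\em all} boundary conditions should
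lead to the same state. For Ising spins this follows from the Lee-Yang theorem
by monotonicity \cite{LM,Ru}, since every boundary condition lies between two
extremal ones. Vector spins carry no such order, and a Lee-Yang theorem covers
only those boundary conditions for which all fields point into one half-space.
Thus the question has remained open even for the XY and Heisenberg models,
whose Lee-Yang theorems date from the 1970s. We settle it for any number of
components. In this paper we
\begin{itemize}
\item[(1)] prove uniqueness of the Gibbs measure in every nonzero field, with
exponential decay of the influence of arbitrary boundary conditions;
\item[(2)] classify the heat semigroups that preserve stability with respect
to a convex cone;
\item[(3)] derive from (2) the correlation inequality on which (1) rests.
\end{itemize}

Let $(V,E)$ be a graph with graph distance $\dist$. Let $B(x,r)$ be the closed
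ball of radius $r$ about $x$, and for $A\subset V$ put
$A_r=\{x\in V:\dist(x,A)\le r\}$. A {\em spin} is a point of the unit sphere
$\Sp\subset\RR^N$, and $d\si$ is the uniform probability measure on $\Sp$ or on
a finite power of $\Sp$. The standard basis of $\RR^N$ is $e_1,\dots,e_N$, and
components of spins are written as superscripts. We fix couplings $J_{xy}$,
$xy\in E$, and field strengths $h_x$, $x\in V$, into which the temperature is
absorbed. For a finite set $\La\subset V$ and $\eta\in\Sp^V$ let
$\mu_\La^\eta$ be the probability measure on $\Sp^\La$ proportional to
\begin{equation}\label{gibbs}
\exp\Big(\sum_{xy\in E,\ \{x,y\}\cap\La\ne\emptyset}J_{xy}\,\si_x\cdot\si_y
+\sum_{x\in\La}h_x\si_x^N\Big)d\si,
\qquad \si_y:=\eta_y\ \text{ for }y\notin\La .
\end{equation}

\begin{definition}
A {\em Gibbs measure} is a probability measure on $\Sp^V$ under which, for each
finite $\La$, the conditional law of the spins in $\La$ given the spins $\eta$
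outside $\La$ is $\mu_\La^\eta$.
\end{definition}

The {\em $O(N)$ model} on $\ZZ^d$ has $J_{xy}=\beta\ge0$ for nearest neighbors
and $h_x=h$. It is the XY model for $N=2$ and the classical Heisenberg model
for $N=3$. Our main result is the following.

\begin{theorem}\label{t-unique}
Let $N\ge2$, $d\ge1$, $\beta\ge0$ and $h\ne0$. The $O(N)$ model on $\ZZ^d$ has
exactly one Gibbs measure $\mu$. Moreover, there are $c,K>0$ such that
$$
|\mu(fg)-\mu(f)\mu(g)|\le K\|f\|_\infty\|g\|_\infty\,|X|\,e^{-c\,\dist(X,Y)}
$$
whenever $f$ and $g$ are bounded measurable functions of the spins in a finite
set $X$ and in an arbitrary set $Y$, respectively.
\end{theorem}

The hypothesis $h\neq0$ cannot be dropped, because for $h=0$, $d\ge3$ and large
$\beta$ the rotation symmetry is broken \cite{FSS}. We deduce
Theorem~\ref{t-unique} from a finite volume estimate that needs no
periodicity. Assume that for some constants $\kappa,\beta,h_-,h_+>0$
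\begin{equation}\label{hyp}
|B(x,r)|\le(r+1)^\kappa,\qquad 0\le J_{xy}\le\beta,\qquad h_-\le h_x\le h_+
\end{equation}
for all $x\in V$, $r\ge0$ and $xy\in E$. Any uniform polynomial bound on the
growth of balls can be written in this form, so all bounded ferromagnetic
couplings of finite range on $\ZZ^d$ are included. Let $\|\mu-\nu\|_X$ be the
supremum of $|\mu(\cS)-\nu(\cS)|$ over the events $\cS$ that depend only on
the spins in $X$.

\begin{theorem}\label{t-mix}
Let $N\ge2$ and assume \eqref{hyp}. There are $c,K>0$, depending only on
$N,\kappa,\beta,h_-,h_+$, such that
$$
\|\mu_\La^\eta-\mu_\La^{\eta'}\|_X\le K\,|X|\,e^{-c\,\dist(X,V\setminus\La)}
$$
for all finite sets $X\subset\La\subset V$ and all $\eta,\eta'\in\Sp^V$.
\end{theorem}

We now describe the algebraic input. Throughout, $\Ga$ is a nonempty open
convex cone in $\RR^n$ with $\Ga\ne\RR^n$.

\begin{definition}
A polynomial $f\in\CC[z_1,\dots,z_n]$ is {\em $\Ga$-stable} if $f(z)\ne0$
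whenever $\Im z\in\Ga$. By $\cQ(\Ga)$ we denote the set of real quadratic forms
that are positive on $\Ga$ and have exactly one positive eigenvalue.
\end{definition}

For the positive orthant this is the stability studied in \cite{BB}, where
preservers are recognized by their symbols. The symbol criterion fails for the
Lorentz cone (Example~\ref{ex-symbol}). Heat semigroups can nevertheless be
classified for every cone.

\begin{theorem}\label{t-heat}
Let $P$ be a real quadratic form in $n$ variables and let $T=P(\partial)$. The
following are equivalent:
\begin{itemize}
\item[(i)] $e^{-tT}f$ is $\Ga$-stable for all $t\ge0$ and all $\Ga$-stable $f$;
\item[(ii)] $e^{-tT}q$ is $\Ga$-stable for all $t\ge0$ and all $q\in\cQ(\Ga)$;
\item[(iii)] the constant $Tq$ is nonnegative for all $q\in\cQ(\Ga)$.
\end{itemize}
\end{theorem}

The wave operator satisfies (iii) for the Lorentz cone. This leads to the next
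inequality, in which the fields may vary from site to site in both size and
direction.

\begin{theorem}\label{t-dom}
Let $N\ge2$, let $\La$ be a finite set, let $J_{xy}\ge0$ for all pairs
$xy\subset\La$, and let $w_x\in\RR^N$ be orthogonal to $e_1$ for all $x\in\La$.
Under the probability measure proportional to
$\exp(\sum J_{xy}\si_x\cdot\si_y+\sum w_x\cdot\si_x)\,d\si$ one has
$$
|\Cov(u\cdot\si_x,\,u'\cdot\si_y)|\le\langle\si_x^1\si_y^1\rangle
$$
for all $x,y\in\La$ and all unit vectors $u,u'$ orthogonal to $e_1$.
\end{theorem}

The passage from Theorem~\ref{t-dom} to Theorem~\ref{t-mix} is the main part of
the paper. We use the random clusters attached to the reflection
$\si^1\mapsto-\si^1$, and there are three steps.

First, we condition on the clusters that meet the boundary. The rest of the
system then becomes a {\em positive mixture} of systems whose fields are
orthogonal to $e_1$, whatever the boundary condition was. Theorem~\ref{t-dom}
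applies to each of these, and distant clusters decouple
(Section~\ref{s-dec}). Second, a small rotation of all spins shows that without
a boundary condition the {\em volume} of a cluster has an exponential tail
(Section~\ref{ss-vol}). Third, we cut the boundary clusters along a shell. The
cost is governed by the number of vertices cut and the gain by the volume that
is detached. A cluster that penetrates deeply would therefore have to grow
faster than any polynomial (Section~\ref{ss-cut}).

\subsubsection*{A short tour of the literature}
For Ising spins, uniqueness in a nonzero field is due to Lebowitz and
Martin-L\"of \cite{LM} and Ruelle \cite{Ru}; for exponential mixing see
\cite{Ott}. For the XY model, Messager, Miracle-Sol\'e and Pfister \cite{MMP}
proved uniqueness among {\em translation invariant} Gibbs measures, see also
\cite{BFL}. Fr\"ohlich and Rodriguez \cite{FR1,FR2} treated models with a
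Lee-Yang theorem, among them $N=2,3$. They proved convergence and exponential
decay of the connected correlations for boundary conditions compatible with
that theorem. Lees and Taggi \cite{LT} proved exponential decay of the
transverse two-point function for all $N\ge2$. Dobrushin's criterion \cite{Ge}
gives uniqueness at high temperature or in a strong field. We know of no
earlier proof of Theorem~\ref{t-unique} for any $N\ge2$ and $d\ge2$.

Lee-Yang theorems for two and three components are in \cite{Du2,DN,LS}, and
inequalities comparing longitudinal and transverse correlations for small $N$
go back to \cite{Du1,DN}. For $N\ge4$ the Lee-Yang property is Conjecture
9.2.27 in \cite{Si}; Kozitsky \cite{Ko} treats chains with $N$ even. We need
this property for all $N$ as an auxiliary step. Having no published proof to
quote, we include one (Lemma~\ref{l-LY}). Stability with respect to a cone
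originates in G\aa rding's work \cite{Ga} and is developed in \cite{CGT,JT}.
For products of half-planes and bounded degrees, the generators of stability
preserving semigroups were classified by Wei \cite{We}.

The cluster representation is that of Wolff \cite{Wo}, in the joint form of
Edwards and Sokal \cite{ES}. Deriving decay from local Ward identities is an
idea of \cite{AS,DLP}. The rotation in Section~\ref{ss-vol} is in the spirit
of Pfister's proof \cite{Pf} of the Mermin-Wagner theorem, and the limits of
translates in Section~\ref{ss-suff} are localizations of polynomials as in
\cite{Ho}.

\section{Basic properties and classification of heat semigroups}\label{s-heat}

\subsection{Conically stable polynomials}

We use Hurwitz' theorem in the following form: a locally uniform limit of
zero-free holomorphic functions on a connected open subset of $\CC^n$ is either
zero-free or identically zero. Fix $e\in\Ga$ and write $\partial_e$ for the
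derivative in the direction $e$. The first lemma is standard, cf.~\cite{Ga}.

\begin{lemma}\label{l-hom}
{\rm(a)} If $p$ is homogeneous and $\Ga$-stable, then $p(e)\ne0$, and $p/p(e)$
has real coefficients and is positive on $\Ga$. If moreover $\deg p=2$, then
$p/p(e)\in\cQ(\Ga)$.

{\rm(b)} If $q\in\cQ(\Ga)$ and $\Im z\in\Ga$, then $q(z)\notin[0,\infty)$.
\end{lemma}

\begin{proof}
(a) Since $p(ie)\ne0$ we may assume that $p(e)=1$. For real $x$ the monic
polynomial $\tau\mapsto p(x+\tau e)=\pm p(-x-\tau e)$ has no zeros in either
open half-plane. So it has real zeros and real coefficients, and $p(x)$ is
real. As $p(iy)\neq0$ for $y\in\Ga$ and $\Ga$ is connected, $p>0$ on $\Ga$. If
$\deg p=2$, the reality of the zeros gives $p\le0$ on the hyperplane
$\partial_ep=0$. Hence $p$ has only one positive eigenvalue.

(b) Suppose that $q(x+iy)\in[0,\infty)$ with $x$ real and $y\in\Ga$. Then $x$
and $y$ are $q$-orthogonal and $q(x)\ge q(y)>0$. Thus $q$ is positive definite
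on a plane, a contradiction.
\end{proof}

Put $\rho(y)=\sup\{r\in\RR:y-re\in\Ga\}$ for $y\in\RR^n$. This function is
finite, positively homogeneous and superadditive, hence Lipschitz. It satisfies
$\rho(y+re)=\rho(y)+r$ and $\Ga=\{\rho>0\}$. For a nonconstant polynomial $f$
let
$$
m(f)=\sup\{\rho(\Im z):f(z)=0\}\in(-\infty,\infty].
$$
Then $f$ is $\Ga$-stable if and only if $m(f)\le0$. Note that $e^{-sT}$ is
invertible on polynomials and preserves their degree.

\begin{lemma}\label{l-cont}
For each $k\ge1$ there is $K$ such that $m(e^{-sT}f)\le m(f)+K|s|^{1/2}$ for
all $s\in\RR$ and all $f$ of degree $k$.
\end{lemma}

\begin{proof}
Suppose that $f$ has no zero within distance $\delta$ of $z$. For
$|w|\le\delta$ the polynomial $\tau\mapsto f(z+\tau w)$ has no zero in the unit
disk, so $|f(z+w)|\le2^k|f(z)|$. Cauchy's estimates now give
$$
|e^{-sT}f(z)-f(z)|\le K_1|f(z)|\sum_{j=1}^k(|s|/\delta^2)^j .
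$$
Hence $e^{-sT}f(z)\ne0$ if $\delta\ge K_2|s|^{1/2}$. Here $K_1,K_2$ depend only
on $k$, $n$ and $T$. The lemma follows because $\rho$ is Lipschitz.
\end{proof}

\subsection{Proof of Theorem \ref{t-heat}}\label{ss-suff}

By Lemma~\ref{l-hom}(b), (i) implies (ii). For $q\in\cQ(\Ga)$ and $r>0$ we have
$(e^{-T}q)(ire)=-r^2q(e)-Tq$. If $Tq<0$ this vanishes for some $r>0$, so (ii)
implies (iii).

Assume (iii). By Hurwitz' theorem it suffices to prove (i) for
$T+\delta\partial_e^2$ with $\delta>0$. Since $\partial_e^2q=2q(e)$, we may
therefore assume that
\begin{equation}\label{strict}
Tq>0\qquad\text{for all }q\in\cQ(\Ga).
\end{equation}
Let $f$ be a nonconstant $\Ga$-stable polynomial, and put $f_t=e^{-tT}f$ and
$m(t)=m(f_t)$. By Lemma~\ref{l-cont} the function $m$ is finite and continuous.
Suppose that $m(t_1)>0$ for some $t_1>0$. Choose $\eps>0$ with
$m(t_1)>\eps t_1$, and let $t_0$ maximize $m(t)-\eps t$ on $[0,t_1]$. Since
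$m(0)\le0$ we have $t_0>0$, and
\begin{equation}\label{maxt}
m(t_0+s)\le m(t_0)+\eps s,\qquad -t_0\le s\le0 .
\end{equation}

\smallskip\noindent{\em Localization.}
Take zeros $z_j$ of $f_{t_0}$ with $\rho(\Im z_j)\to m(t_0)$. Choose constants
$c_j$ so that the coefficient vector of $c_jf_{t_0}(z_j+\cdot)$ has norm one.
Along a subsequence these polynomials converge to a polynomial $g\not\equiv0$
with $g(0)=0$. Since $T$ commutes with translations,
$$
c_jf_{t_0+s}(z_j+z)\longrightarrow U(s,z):=(e^{-sT}g)(z),
$$
and $U(s,\cdot)\not\equiv0$. Let $-t_0\le s\le0$ and $\delta>0$. By
\eqref{maxt} and superadditivity, for large $j$ the left side has no zero in
the convex open set $\{\rho(\Im z)>\eps s+\delta\}$. Hurwitz' theorem yields
\begin{equation}\label{star}
U(s,z)=0\ \text{ and }\ -t_0\le s\le0\quad\Longrightarrow\quad
\rho(\Im z)\le\eps s .
\end{equation}
In particular $g$ is $\Ga$-stable. Let $p$ be its lowest nonzero homogeneous
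part, of degree $r\ge1$. Then $p(z)=\lim_{a\downarrow0}a^{-r}g(az)$ is
$\Ga$-stable. By Lemma~\ref{l-hom}(a) we may multiply $g$ by a constant so that
$p(e)=1$, and then $p$ is real and positive on $\Ga$.

\smallskip\noindent{\em The case $r\ge2$.}
As $a\downarrow0$ we have $a^{-r}U(-a^2,az)\to(e^Tp)(z)$. So $e^Tp$ is
$\Ga$-stable by \eqref{star}, and the real polynomial
$$
(e^Tp)(\tau e)=\tau^r+(Tp)(e)\,\tau^{r-2}+\cdots
$$
has only real zeros. The sum of their squares is $-2(Tp)(e)$, whence
$(Tp)(e)\le0$.

Now consider $q=\partial_e^{r-2}p$. If $\Im z\in\Ga$, all $r$ zeros of
$\tau\mapsto p(z+\tau e)$ lie in the open lower half-plane, so $q(z)\neq0$ by
the Gauss-Lucas theorem. Since $q(e)=r!/2$, Lemma~\ref{l-hom}(a) gives
$q\in\cQ(\Ga)$. But $Tq=\partial_e^{r-2}Tp=(r-2)!\,(Tp)(e)\le0$, contrary to
\eqref{strict}.

\smallskip\noindent{\em The case $r=1$.}
Write $g=p+g_2+O(|z|^3)$ with $g_2$ homogeneous of degree two. Let $Q$ be the
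real quadratic form given by $Q(x)=-\Im g_2(x)$ for real $x$. For $v\in\Ga$ we
can factor $g(\tau v)=p(v)\tau\prod_j(1-\tau/\tau_j)$ with $\Im\tau_j\le0$.
Therefore
$$
Q(v)=p(v)\sum_j\Im(1/\tau_j)\ge0 .
$$
Next let $x$ be real with $p(x)=0$. By the implicit function theorem, for small
real $\tau$ there is a solution $\lambda=-g_2(x)\tau^2+O(\tau^3)$ of
$g(\tau x+\lambda e)=0$. Stability forces $\Im\lambda\le0$, so $Q(x)\le0$. Thus
for each $\delta>0$ the form $Q+\delta p^2$ is positive on $\Ga$ and
nonpositive on a hyperplane, and it belongs to $\cQ(\Ga)$. Letting $\delta\to0$
we get $TQ\ge0$.

Finally, for small $s$ the equation $U(s,\lambda e)=0$ has a solution
$\lambda=s\,Tg_2+O(s^2)$. For $s<0$ we obtain from \eqref{star} that
$$
|s|\,TQ+O(s^2)=\Im\lambda=\rho(\Im(\lambda e))\le-\eps|s| ,
$$
which is impossible as $s\uparrow0$.

Both cases are contradictory, so $m(t)\le0$ for all $t\ge0$. This proves (i).
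\qed

\subsection{The Lorentz cone}

For $z\in\CC^N$ write $\hat z=(z_2,\dots,z_N)$. The dot product of complex
vectors is bilinear. Put
$$
\Ga_N=\{y\in\RR^N:y_1>|\hat y|\},\qquad q_N(z)=z_1^2-\hat z\cdot\hat z,\qquad
\Box=q_N(\partial).
$$
The substitution $z=(iw_1,\hat w)$ identifies the tube over $\Ga_N$ with the
convex cone
$$
\Omega=\{w\in\CC^N:\Re w_1>|\Im\hat w|\}.
$$

\begin{corollary}\label{c-lor}
{\rm(a)} If $w\in\Omega$, then $w\cdot w\notin(-\infty,0]$.

{\rm(b)} Let $\xi$ be a standard Gaussian vector in $\RR^N$ and let $t\ge0$. If
a polynomial $f$ has no zeros in $\Omega$, then neither has
$w\mapsto\EE f(w+\sqrt t\,\xi)$.
\end{corollary}

\begin{proof}
The substitution turns $w\cdot w$ into $-q_N(z)$, so (a) follows from
Lemma~\ref{l-hom}(b). It turns the Laplacian into $-\Box$, so the operator in
(b) becomes $e^{-t\Box/2}$. We check condition (iii) of Theorem~\ref{t-heat}.
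Let $q\in\cQ(\Ga_N)$. Completing the square in $z_1$ gives
$q(z)=(a\cdot z)^2-R(\hat z)$ with $a\in\RR^N$, and the form $R$ is positive
semidefinite because $q$ has only one positive eigenvalue. Thus $a\cdot y\ne0$
on $\Ga_N$, which implies $|a_1|\ge|\hat a|$. Hence
$\Box q=2(a_1^2-|\hat a|^2)+2\operatorname{tr}R\ge0$.
\end{proof}

\begin{example}\label{ex-symbol}
Corollary~\ref{c-lor}(b) cannot be read off from a symbol. Let $N\ge3$ and
$S=q_N(\partial+e_1)$. The signed symbol $q_N(e_1-w)$ used in \cite{BB} is
$\Ga_N$-stable. The Fischer-Fock adjoint of $S$ is multiplication by
$q_N(z+e_1)$, which preserves $\Ga_N$-stability. Yet
$Sq_N=q_N(z+2e_1)+2N-4$ vanishes at $z=(-2+i\sqrt{2N-4})e_1$. So neither the
symbol criterion nor the duality theorem of \cite{BB} extends to $\Ga_N$.
\end{example}

\section{Domination by the transverse correlation}\label{s-dom}

Let $\La$ and $J_{xy}$ be as in Theorem~\ref{t-dom}. For $w\in(\CC^N)^\La$ put
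$$
\mathcal Z(w)=\int_{\Sp^\La}\exp\Big(\sum_{xy}J_{xy}\si_x\cdot\si_y
+\sum_xw_x\cdot\si_x\Big)d\si .
$$

\begin{lemma}\label{l-LY}
The function $\mathcal Z$ is a locally uniform limit of polynomials without
zeros in $\Omega^\La$.
\end{lemma}

\begin{proof}
The Bessel function of order $N/2-1$ has only real zeros. If $j_k$ are its
positive zeros, its product formula \cite[Chapter XV]{Wa} reads
$$
\Phi(u):=\int_\Sp e^{u\cdot\si}d\si
=\prod_{k\ge1}\Big(1+\frac{u\cdot u}{j_k^2}\Big),\qquad u\in\CC^N.
$$
The partial products $\Phi_m$ have no zeros in $\Omega$, by
Corollary~\ref{c-lor}(a). They satisfy $|\Phi_m(u)|\le\Phi(|u|e_1)\le e^{|u|}$.
Attach independent standard Gaussian vectors $\xi_{xy}$ to the unordered pairs
$xy$. Since the spins have length one,
$$
e^{J_{xy}\si_x\cdot\si_y}
=e^{-J_{xy}}\,\EE\exp\big(\sqrt{J_{xy}}\,\xi_{xy}\cdot(\si_x+\si_y)\big).
$$
By dominated convergence, $\mathcal Z$ is therefore the locally uniform limit
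of the polynomials
$$
e^{-\sum J_{xy}}\;\EE\prod_{x\in\La}
\Phi_m\Big(w_x+\sum_{y\ne x}\sqrt{J_{xy}}\,\xi_{xy}\Big).
$$
It remains to see that averaging over one vector $\xi_{xy}$ preserves the
absence of zeros in $\Omega^\La$. Let $\Psi$ be a polynomial without zeros
there and fix $w\in\Omega^\La$. Choose $\eps>0$ such that $w_x-\eps e_1$ and
$w_y-\eps e_1$ lie in $\Omega$. Let $f(u)$ be the value of $\Psi$ after
$u-\eps e_1$ is added to both $w_x$ and $w_y$. Then $f$ has no zeros in
$\Omega$, and we apply Corollary~\ref{c-lor}(b) at the point $u=\eps e_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-dom}]
Let $v\in(\CC^N)^\La$ equal $e_1+iu$ at $x$ and $0$ elsewhere. Let $v'$ equal
$e_1+iu'$ at $y$ and $0$ elsewhere. If $\zeta\in\Omega^\La$ and $\Re\tau\ge0$,
then $\zeta+\tau v\in\Omega^\La$. So if a polynomial $\Psi$ has no zeros in
$\Omega^\La$, the zeros $\tau_j$ of $\tau\mapsto\Psi(\zeta+\tau v)$ have
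negative real parts, and
$$
\Re\frac{\partial_v\Psi(\zeta)}{\Psi(\zeta)}=-\sum_j\Re\frac1{\tau_j}\ge0 .
$$
The function $\mathcal Z$ has no zeros near the given real point $w$. By
Lemma~\ref{l-LY} and continuity, $\Re\partial_v\log\mathcal Z\ge0$ at all
points of the closure of $\Omega^\La$ that are close to $w$. These include
$w+tv'$ for small $t\ge0$. At $t=0$ the value is $\langle\si_x^1\rangle$, which
is zero by reflection symmetry. The derivative at $t=0$ is therefore
nonnegative:
$$
0\le\Re\,\partial_{v'}\partial_v\log\mathcal Z(w)
=\langle\si_x^1\si_y^1\rangle-\Cov(u\cdot\si_x,\,u'\cdot\si_y).
$$
Replacing $u$ by $-u$ gives the other half of the inequality.
\end{proof}

\section{Equatorial fields and decoupling of clusters}\label{s-dec}

From now on we assume $N\ge2$ and \eqref{hyp}. All degrees are at most
$D:=2^\kappa$. The letters $c$ and $K$ denote positive constants that depend
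only on $N,\kappa,\beta,h_-,h_+$ and may change from line to line. We write
$\si_x=(s_x,\hat\si_x)$, so that $s_x=\si_x^1$.

\subsection{The cluster representation}

For a finite set $\La\subset V$ and an additional field $b\in(\RR^N)^\La$ let
$$
H_\La(\si)=\sum_{xy\in E,\ xy\subset\La}J_{xy}\si_x\cdot\si_y
+\sum_{x\in\La}h_x\si_x^N,\qquad
Z_\La(b)=\int e^{H_\La(\si)+b\cdot\si}d\si,
$$
where $b\cdot\si=\sum_xb_x\cdot\si_x$. We call $b$ {\em equatorial} if every
$b_x$ is orthogonal to $e_1$. The boundary condition in \eqref{gibbs} amounts
to a field $b$ supported on the vertices that have a neighbor outside $\La$.
In general it is not equatorial.

Define a probability measure $\phi_{\La,b}$ on spins and edges as follows.
Choose $\si$ with density $e^{H_\La+b\cdot\si}/Z_\La(b)$. Given $\si$, declare
the edges $xy\subset\La$ {\em open} independently with probabilities
$$
p_{xy}=1-\exp\big(-J_{xy}(s_xs_y+|s_xs_y|)\big),
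$$
and {\em closed} otherwise. Note that
\begin{equation}\label{pbound}
p_{xy}\le2\beta|s_x|,\qquad 1-p_{xy}\ge e^{-2\beta}.
\end{equation}
We write $x\leftrightarrow y$ if $x$ and $y$ are joined by an open path. The
classes of this relation are the {\em clusters}, and $C(X)$ is the union of the
clusters that meet $X$. The weights of a closed edge and of an open edge are
\begin{align}
e^{J_{xy}\si_x\cdot\si_y}(1-p_{xy})
&=e^{J_{xy}\hat\si_x\cdot\hat\si_y}\,e^{-J_{xy}|s_xs_y|},\label{closed}\\
e^{J_{xy}\si_x\cdot\si_y}\,p_{xy}
&=e^{J_{xy}\hat\si_x\cdot\hat\si_y}\,2\sinh(J_{xy}|s_xs_y|)\,
\mathbf 1_{\{s_xs_y>0\}}.\notag
\end{align}

Suppose that $b$ is equatorial, and condition on $\hat\si$ and on the edges.
This fixes all $|s_x|$. By the formulas above, the sign of $s$ is constant on
each cluster, and the signs of the clusters are independent and uniform.
Writing $\langle\cdot\rangle$ for expectation under $\phi_{\La,b}$, we get
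\begin{equation}\label{G}
G(x,y):=\langle s_xs_y\rangle
=\big\langle|s_xs_y|\,\mathbf 1_{\{x\leftrightarrow y\}}\big\rangle\ge0,
\qquad |\langle f(\hat\si)\,s_xs_y\rangle|\le\|f\|_\infty\,G(x,y).
\end{equation}

The next lemma is a local form of the decay proved in \cite{LT}. It is
important that the field is arbitrary, apart from being equatorial, on both
sides of the shell $A_\ell\setminus A$.

\begin{lemma}\label{l-ward}
Let $\ell\ge1$ and $A_\ell\subset\La$. If $b$ is equatorial and vanishes on
$A_\ell\setminus A$, then $G(x,y)\le K|\La|e^{-c\ell}$ for all $x\in A$ and
$y\in\La\setminus A_\ell$.
\end{lemma}

\begin{proof}
We may assume that $\ell\ge2$. Let $u\in A_\ell\setminus A$. The vector field
$\si_u^N\,\partial/\partial s_u-s_u\,\partial/\partial\si_u^N$ generates
rotations of $\si_u$. Applied to $s_ye^{H_\La+b\cdot\si}$ it therefore gives a
function with integral zero, which means that
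\begin{equation}\label{ward}
h_uG(u,y)=\sum_{v\in\La,\ uv\in E}I_{uv},\qquad
I_{uv}:=J_{uv}\big\langle(\si_u^Ns_v-s_u\si_v^N)s_y\big\rangle .
\end{equation}
Here $I_{uv}=-I_{vu}$, and $|I_{uv}|\le\beta\,(G(u,y)+G(v,y))$ by \eqref{G}. Put
$$
k=\lfloor\ell/2\rfloor,\qquad U_j=\{u\in\La:|\dist(u,A)-k|\le j\},\qquad
t_j=\sum_{u\in U_j}G(u,y).
$$
For $1\le j\le k-1$ we may sum \eqref{ward} over $U_j$. The edges inside $U_j$
cancel, and an edge leaving $U_j$ has both ends in $U_{j+1}\setminus U_{j-1}$.
Hence
$$
h_-t_{j-1}\le h_-t_j\le\beta D\,(t_{j+1}-t_{j-1}).
$$
Since $t_k\le|\La|$, iteration gives $t_0\le K|\La|e^{-c\ell}$.

If $x\leftrightarrow y$, there is an open edge $uv$ with $u\in U_0$ such that
$y$ is joined to $u$ by an open path not using $uv$. Given $\si$ the edges are
independent, so \eqref{pbound} and \eqref{G} give $G(x,y)\le2\beta D\,t_0$.
\end{proof}

\subsection{Factorization of partition functions}

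We write $M=e^{\pm\delta}M'$ to mean $e^{-\delta}M'\le M\le e^{\delta}M'$.

\begin{lemma}\label{l-fact}
Let $\ell\ge1$ and $A_\ell\subset\La$. Let $a$ and $b$ be equatorial fields of
any size, supported in $A$ and in $\La\setminus A_\ell$, respectively. Then
$$
Z_\La(a+b)\,Z_\La(0)=e^{\pm\delta}Z_\La(a)\,Z_\La(b),\qquad
\delta=K|\La|^3e^{-c\ell}.
$$
\end{lemma}

\begin{proof}
Put
$$
\Theta(a,b)=\log\frac{Z_\La(a+b)Z_\La(0)}{Z_\La(a)Z_\La(b)}
=\int_0^1\!\!\int_0^1\Cov_{\phi_{\La,\,ta+t'b}}(a\cdot\si,\,b\cdot\si)\,dt\,dt',
$$
and let $R\ge1$. The total field $h_xe_N+ta_x+t'b_x$ is orthogonal to $e_1$. So
if all $|a_x|$ and $|b_y|$ are at most $R$, then Theorem~\ref{t-dom} and
Lemma~\ref{l-ward} give
\begin{equation}\label{bounded}
|\Theta(a,b)|\le KR^2|\La|^3e^{-c_0\ell},
\end{equation}
where $c_0$ is the rate in Lemma~\ref{l-ward}.

Larger fields can be truncated. Let $v\in\RR^N$ with $|v|\ge R$. By Laplace's
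method, $|\si-v/|v||$ has mean at most $KR^{-1/2}$ under the probability
measure on $\Sp$ proportional to $e^{v\cdot\si}d\si$. Hence, uniformly for
$|w|\le h_++\beta D$,
$$
\int_\Sp e^{(v+w)\cdot\si}d\si
=\exp\Big(\frac{w\cdot v}{|v|}+O(R^{-1/2})\Big)\int_\Sp e^{v\cdot\si}d\si .
$$
Suppose that $|a_x|>R$, and replace $a_x$ by $Ra_x/|a_x|$. Integrating over
$\si_x$ first, we see that $Z_\La(a+b)$ and $Z_\La(a)$ are multiplied by the
same constant, up to factors $\exp(O(R^{-1/2}))$. So $\Theta$ changes by at
most $KR^{-1/2}$. The same applies to $b$. Truncating at one vertex after
another and using \eqref{bounded}, we find for all $a$ and $b$ that
$$
|\Theta(a,b)|\le K|\La|R^{-1/2}+KR^2|\La|^3e^{-c_0\ell}.
$$
Now take $R=e^{c_0\ell/3}$.
\end{proof}

Let $F\subset\La$ and $\tau\in\Sp^F$. If the spins in $F$ equal $\tau$ and all
edges leaving $F$ are closed, then by \eqref{closed} the other spins receive
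the weight
$$
W_{F,\tau}(\si)=\prod_{xy\in E,\ x\in F,\ y\in\La\setminus F}
\exp\big(J_{xy}(\hat\tau_x\cdot\hat\si_y-|\tau_x^1|\,|s_y|)\big).
$$
Put
$$
Z[F,\tau]=\int_{\Sp^{\La\setminus F}}
W_{F,\tau}(\si)\,e^{H_{\La\setminus F}(\si)}d\si .
$$

\begin{lemma}\label{l-mixture}
Let $\ell\ge3$, $A_\ell\subset\La$, $F\subset A$ and
$F'\subset\La\setminus A_\ell$. For all $\tau\in\Sp^F$ and $\tau'\in\Sp^{F'}$,
$$
Z[F\cup F',(\tau,\tau')]\,Z_\La(0)=e^{\pm\delta}Z[F,\tau]\,Z[F',\tau'],\qquad
\delta=K|\La|^3e^{-c\ell}.
$$
\end{lemma}

\begin{proof}
For $\alpha\ge0$ the function $r\mapsto e^{-\alpha\sqrt r}$ is completely
monotone. By Bernstein's theorem it is the Laplace transform of a probability
measure $\pi_\alpha$ on $[0,\infty)$. On the sphere $s^2=1-|\hat\si|^2$. With
$\xi$ a standard Gaussian vector in $\RR^{N-1}$ we obtain
$$
e^{-\alpha|s|}=\int e^{-ts^2}d\pi_\alpha(t)
=\int e^{-t}\;\EE\,e^{\sqrt{2t}\,\xi\cdot\hat\si}\,d\pi_\alpha(t).
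$$
Consequently $W_{F,\tau}(\si)=\int e^{a\cdot\si}d\nu(a)$, where $\nu$ is a
positive measure on the equatorial fields supported on the neighbors of $F$ in
$\La\setminus F$. In the same way
$W_{F',\tau'}(\si)=\int e^{b\cdot\si}d\nu'(b)$. No edge joins $F$ to $F'$, so
the weight for $F\cup F'$ is the product of these two. It is thus enough to
prove
\begin{equation}\label{removed}
Z_{\La\setminus(F\cup F')}(a+b)\,Z_\La(0)
=e^{\pm\delta}Z_{\La\setminus F}(a)\,Z_{\La\setminus F'}(b)
\end{equation}
for such $a$ and $b$, and to integrate against $\nu\otimes\nu'$.

To remove the vertices of $F$ we pin their spins at $e_N$ and cancel their
effect on the neighbors. Define $a^R$ on $\La$ by
$$
a^R_x=Re_N\quad(x\in F),\qquad
a^R_y=a_y-\sum_{x\in F,\ xy\in E}J_{xy}e_N\quad(y\notin F),
$$
and define $b^R$ likewise from $b$ and $F'$. These fields are equatorial, and
they are supported in $A_1$ and in $\La\setminus A_{\ell-1}$. Put
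$$
\gamma_F(R)=e^{H_F(e_N,\dots,e_N)}\Big(\int_\Sp e^{R\si^N}d\si\Big)^{|F|}.
$$
As $R\to\infty$,
$$
\frac{Z_\La(a^R)}{\gamma_F(R)}\to Z_{\La\setminus F}(a),\quad
\frac{Z_\La(b^R)}{\gamma_{F'}(R)}\to Z_{\La\setminus F'}(b),\quad
\frac{Z_\La(a^R+b^R)}{\gamma_F(R)\gamma_{F'}(R)}\to
Z_{\La\setminus(F\cup F')}(a+b).
$$
Lemma~\ref{l-fact}, with $A_1$ and $\ell-2$ in place of $A$ and $\ell$, holds
uniformly in $R$. This gives \eqref{removed}.
\end{proof}

In the next statement the field need not be equatorial.

\begin{proposition}\label{p-dec}
Let $\ell\ge3$, $X\subset A$, $A_\ell\subset\La$ and
$\Sigma\subset\La\setminus A_\ell$. Let $b$ be any field supported in $\Sigma$,
and put $\cG=\{C(\Sigma)\cap A_\ell=\emptyset\}$. Let
$\cE\subset\{C(X)\subset A\}$ be an event determined by the set $C(X)$ and the
spins in it. Then
$$
\phi_{\La,b}(\cE\cap\cG)=e^{\pm\delta}\,\phi_{\La,0}(\cE)\,\phi_{\La,b}(\cG),
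\qquad\delta=K|\La|^3e^{-c\ell}.
$$
\end{proposition}

\begin{proof}
Let $X\subset F\subset A$. The event $C(X)=F$ says that all edges leaving $F$
are closed, and that each vertex of $F$ is joined to $X$ by an open path inside
$F$. Let $I(F,\tau)$ be $e^{H_F(\tau)}$ times the probability of the second
condition given $\si_F=\tau$. For $\Sigma\subset F'\subset\La\setminus A_\ell$
define $I'(F',\tau')$ in the same way, with $\Sigma$ in place of $X$ and with
the extra factor $e^{b\cdot\tau'}$. Since $b$ vanishes outside $F'$, we have
the following densities.
\begin{itemize}
\item Under $\phi_{\La,0}$, the pair $(C(X),\si_{C(X)})$ has density
$I(F,\tau)Z[F,\tau]/Z_\La(0)$ at $(F,\tau)$.
\item Under $\phi_{\La,b}$, the pair $(C(\Sigma),\si_{C(\Sigma)})$ has density
$I'(F',\tau')Z[F',\tau']/Z_\La(b)$ at $(F',\tau')$.
\item Under $\phi_{\La,b}$, the two pairs have joint density
$$I(F,\tau)\,I'(F',\tau')\,Z[F\cup F',(\tau,\tau')]/Z_\La(b).$$
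\end{itemize}
By Lemma~\ref{l-mixture} the third density is $e^{\pm\delta}$ times the product
of the first two. Sum and integrate over $(F,\tau)$ in $\cE$ and over all
$(F',\tau')$.
\end{proof}

\section{The size of clusters and uniqueness}\label{s-main}

\subsection{Volumes in the absence of a boundary condition}\label{ss-vol}

\begin{proposition}\label{p-vol}
For all finite sets $X\subset\La$ and all $n\ge1$,
$$
\phi_{\La,0}(|C(X)|\ge n)\le K2^{|X|}e^{-cn}.
$$
\end{proposition}

\begin{proof}
Write $C=C(X)$ and $M=\sum_{x\in C}|s_x|$. For $0<\theta<1$ let $R_\theta$ be
the rotation in the $(e_1,e_N)$-plane given by
$$
(R_\theta\si)^1=s\cos\theta+\si^N\sin\theta,\qquad
(R_\theta\si)^N=\si^N\cos\theta-s\sin\theta .
$$
Put $b_x=h_x(R_\theta e_N-e_N)$. The total field at $x$ is then
$h_xR_\theta e_N$, and so $Z_\La(b)=Z_\La(0)$.

We compare the densities of $(C,\si_C)$ at $(F,\tau)$ under $\phi_{\La,b}$ and
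under $\phi_{\La,0}$, computed as in the proof of Proposition~\ref{p-dec}. In
the first one, substitute $R_\theta\si_y$ for $\si_y$ at every $y\notin F$.
This restores the original field outside $F$, and the ratio of the two
densities becomes
\begin{equation}\label{ratio}
\exp\Big(\sum_{x\in F}b_x\cdot\tau_x\Big)\;
\EE'\Big[\frac{W_{F,\tau}(R_\theta\si)}{W_{F,\tau}(\si)}\Big].
\end{equation}
Here $\EE'$ refers to the probability measure proportional to
$W_{F,\tau}e^{H_{\La\setminus F}}d\si$.

This measure has two properties. It is invariant under changing the sign of
all $s_y$ at once. Also, the conditional law of each spin given the others has
density at most $K$, so $|s_y|\le\theta$ has probability at most $K\theta$. The
first property gives $|\EE'[(R_\theta\si_y)^N-\si_y^N]|\le\theta^2$. Both
together, with the identity $|u+v|+|u-v|=2\max(|u|,|v|)$, give
$$
\EE'\big[|(R_\theta\si_y)^1|-|s_y|\big]
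=\EE'\big[\max(|s_y|\cos\theta,\,|\si_y^N|\sin\theta)-|s_y|\big]
\le\theta\,\EE'\mathbf 1_{\{|s_y|\le\theta\}}\le K\theta^2 .
$$
At most $D|F|$ edges leave $F$. By Jensen's inequality the expectation in
\eqref{ratio} is thus at least $e^{-K\theta^2|F|}$. Moreover
$b_x\cdot\tau_x\ge h_x\tau_x^1\sin\theta-h_+\theta^2$. Since $\phi_{\La,b}$ has
total mass one, we conclude that
$$
\phi_{\La,0}\Big[\exp\Big(\sin\theta\sum_{x\in C}h_xs_x-K_0\theta^2|C|\Big)\Big]
\le1
$$
with a constant $K_0$ independent of $\theta$. The set $C$ consists of at most
$|X|$ clusters. Given $\hat\si$ and the edges, all of them are positive with
probability at least $2^{-|X|}$. Hence
\begin{equation}\label{expmom}
\phi_{\La,0}\big[\exp(h_-M\sin\theta-K_0\theta^2|C|)\big]\le2^{|X|}.
\end{equation}

It remains to compare $M$ with $|C|$. There are at most $2^{Dn}$ possible
values of $C$ of cardinality $n$, because a breadth-first search from $X$
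identifies $C$ by at most $Dn$ membership questions. If $|C|=n$ and
$M<\eps n/2$, then $|s_x|\le\eps$ on at least half of $C$. By the bound on
conditional densities, which also holds under $\phi_{\La,0}$, the probability
that $|s_x|\le\eps$ on a given set $Y$ is at most $(K\eps)^{|Y|}$. So we can
fix a small constant $\eps>0$ such that
$$
\phi_{\La,0}(|C|=n,\ M<\eps n/2)\le2^{Dn}2^n(K\eps)^{n/2}\le e^{-n}.
$$
By \eqref{expmom},
$$
\phi_{\La,0}(|C|=n,\ M\ge\eps n/2)
\le2^{|X|}\exp\big(-n(\tfrac12h_-\eps\sin\theta-K_0\theta^2)\big).
$$
Fix $\theta$ so small that $\frac12h_-\eps\sin\theta>K_0\theta^2$, and sum over
the cardinalities.
\end{proof}

\subsection{Clusters attached to the boundary}\label{ss-cut}

\begin{lemma}\label{l-cut}
Let $x\in V$, $L\ge1$, $\La=B(x,L)$ and $\Sigma=\La\setminus B(x,L-1)$. For
every field $b$ supported in $\Sigma$,
$$
\phi_{\La,b}(x\in C(\Sigma))\le K\exp(-cL^{1/3}).
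$$
\end{lemma}

\begin{proof}
We may assume that $L$ is large. Put $\ell=\lfloor L^{1/3}\rfloor$,
$B_r=B(x,r)$ and $n(r)=|C(\Sigma)\cap B_r|$. We claim that for each integer $r$
with $1\le r<L-\ell$,
\begin{equation}\label{iso}
\phi_{\La,b}\Big(n(r)>\ell\,\big(n(r+\ell)-n(r-1)\big)\Big)\le e^{-c\ell}.
\end{equation}
For a subset $Y$ of the shell $B_{r+\ell}\setminus B_{r-1}$, let $\cF_Y$ be the
event that $C(\Sigma)$ meets the shell exactly in $Y$ and that $n(r)>\ell|Y|$.
The event in \eqref{iso} is the union of the $\cF_Y$. Every path from $B_r$ to
$\Sigma$ meets the shell, so $\cF_\emptyset$ is empty.

Let $|Y|=k\ge1$ and $X=Y\cap B_r$. Take a configuration in $\cF_Y$ and close
all edges that meet $Y\setminus X$, leaving the spins as they are. There are at
most $Dk$ such edges. This has two effects.
\begin{itemize}
\item The new $C(\Sigma)$ does not meet $B_{r+\ell}$. Indeed, an old open path
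from $\Sigma$ can enter $B_{r+\ell}$ only at a vertex of $Y\setminus X$.
\item The new $C(X)$ equals the old $C(\Sigma)\cap B_r$. Indeed, an old open
path from a vertex of $B_r$ to $\Sigma$ reaches $X$ before it leaves $B_r$, and
no edge inside $B_r$ has been changed. Conversely, an old open path from $X$
stays in the old $C(\Sigma)$, and it can leave $B_r$ only through
$Y\setminus X$.
\end{itemize}
The new configuration therefore lies in $\cE\cap\cG$, where
$$
\cE=\{C(X)\subset B_r,\ |C(X)|>\ell k\},\qquad
\cG=\{C(\Sigma)\cap B_{r+\ell}=\emptyset\}.
$$
Given $\si$ the edges are independent, and by \eqref{pbound} each is closed
with probability at least $e^{-2\beta}$. So
$\phi_{\La,b}(\cF_Y)\le e^{2\beta Dk}\phi_{\La,b}(\cE\cap\cG)$. We apply
Proposition~\ref{p-dec} with $A=B_r$. As $|\La|\le(L+1)^\kappa$, we have
$\delta\le1$ for large $L$. With Proposition~\ref{p-vol} we get
$$
\phi_{\La,b}(\cF_Y)\le e^{2\beta Dk+1}\phi_{\La,0}(\cE)\le(Ke^{-c\ell})^k .
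$$
There are at most $|\La|^k$ sets $Y$ of cardinality $k$. Summing over $k\ge1$
and decreasing $c$ gives \eqref{iso} for large $L$.

By \eqref{iso}, outside an event of probability at most $Le^{-c\ell}$ we have
$$
n(r+\ell)\ge n(r-1)+n(r)/\ell\ge(1+1/\ell)\,n(r-1),\qquad1\le r<L-\ell .
$$
Iterating from $r=1$ we find, with $j=\lfloor(L-1)/(\ell+1)\rfloor$, that
$$
(L+1)^\kappa\ge n(j(\ell+1))\ge(1+1/\ell)^j\,n(0)\ge e^{\ell/2}\,n(0).
$$
For large $L$ this forces $n(0)=0$, that is, $x\notin C(\Sigma)$.
\end{proof}

Since Lemma~\ref{l-cut} is uniform in $b$, a standard coarse graining improves
the rate.

\begin{proposition}\label{p-exp}
Let $\La$ be finite, let $B(x,n)\subset\La$, and let $b$ be any field that
vanishes on $B(x,n)$. Then
$$
\phi_{\La,b}\big(x\leftrightarrow y\text{ for some $y$ with }\dist(x,y)\ge n\big)
\le Ke^{-cn}.
$$
\end{proposition}

\begin{proof}
By Lemma~\ref{l-cut} we can fix a constant $L$ for which the probability in
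that lemma is at most $p:=e^{-1}(2L+3)^{-\kappa}$. Call a vertex $u$ {\em bad}
if an open path inside $B(u,L)$ joins it to a vertex at distance $L$ from $u$.

Suppose that $u_1,\dots,u_m$ have mutual distances at least $2L+2$ and that all
balls $B(u_i,L)$ lie in $B(x,n)$. These balls are disjoint and no edge joins
two of them. Given the spins outside the balls, the configurations inside them
are independent, and each has a law of the kind considered in
Lemma~\ref{l-cut}. So the probability that all $u_i$ are bad is at most $p^m$.

Let $m=\lfloor n/(2L+2)\rfloor$; we may assume that $m\ge1$. Consider an open
path from $x$ to a vertex at distance $n$. Put $u_1=x$, and for $i<m$ let
$u_{i+1}$ be the vertex that follows the last visit of the path to
$B(u_i,2L+1)$. Then $\dist(u_i,u_{i+1})=2L+2$. Inductively
$B(u_i,2L+1)\subset B(x,n-1)$ for $i\le m$, so the path does leave each of
these balls. Thus $u_1,\dots,u_m$ are well defined and bad, and their mutual
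distances are at least $2L+2$. There are at most $(2L+3)^{\kappa m}$ such
sequences, so the probability in question is at most $e^{-m}$.
\end{proof}

\subsection{Proofs of Theorems \ref{t-mix} and \ref{t-unique}}

\begin{proof}[Proof of Theorem \ref{t-mix}]
It suffices to prove the bound $K|X|e^{-c\ell}$ for each integer $\ell\ge3$
with $X_{4\ell}\subset\La$. Under $\mu_\La^\eta$ the law of the spins in
$X_{4\ell}$ is a mixture of measures $\mu_{X_{4\ell}}^{\zeta}$, so we may
assume that $\La=X_{4\ell}$. Then $\mu_\La^\eta$ is the law of the spins under
$\phi_{\La,b}$, for a field $b$ supported in
$\Sigma=X_{4\ell}\setminus X_{4\ell-1}$.

Put $A=X_\ell$ and $\cG=\{C(\Sigma)\cap X_{2\ell}=\emptyset\}$. If $\cG$ fails,
or if $C(X)\not\subset A$, then some vertex of $X_{2\ell}$ is joined by an open
path to a vertex at distance $\ell$ from it. The field $b$ vanishes on
$X_{3\ell}$. By Proposition~\ref{p-exp} these events have probability at most
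$K|\La|e^{-c\ell}$, under both $\phi_{\La,b}$ and $\phi_{\La,0}$.

Let $\cS$ be an event depending only on the spins in $X$. Apply
Proposition~\ref{p-dec} to $\cE=\cS\cap\{C(X)\subset A\}$. If $\delta\le1$, it
shows together with the preceding bounds that
$$
|\phi_{\La,b}(\cS)-\phi_{\La,0}(\cS)|\le K|\La|^3e^{-c\ell},
$$
and if $\delta>1$ this is trivial. The left side is at most one, so it is also
bounded by the cube root of the right side. Since
$|\La|\le|X|(4\ell+1)^\kappa$, it is at most $K|X|e^{-c\ell}$. The measure
$\phi_{\La,0}$ does not depend on $\eta$, and the triangle inequality completes
the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-unique}]
Reflecting all spins if necessary, we may assume that $h>0$. Then \eqref{hyp}
holds for suitable constants. A Gibbs measure exists by compactness \cite{Ge}.
Under any Gibbs measure the law of the spins in $X_r$ is a mixture of the
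measures $\mu_{X_r}^\eta$. By Theorem~\ref{t-mix}, two Gibbs measures $\mu$ and
$\mu'$ therefore satisfy $\|\mu-\mu'\|_X\le K|X|e^{-cr}$ for all finite $X$ and
all $r$. Hence $\mu=\mu'$.

For the covariance bound we may assume that $r=\dist(X,Y)\ge1$. Then $g$
depends only on the spins outside $\La=X_{r-1}$, so
$$
\mu(fg)-\mu(f)\mu(g)=\int\big(\mu_\La^\eta(f)-\mu(f)\big)\,g(\eta)\,d\mu(\eta).
$$
By Theorem~\ref{t-mix} the first factor under the integral is at most
$2K\|f\|_\infty|X|e^{-cr}$ in absolute value.
\end{proof}

\end{document}
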